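\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\bb}{\mathsf b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\bf Pure Braids, Prescribed Integrals and Periodic Solutions of the Classical $N$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the planar Newtonian $N$-body problem with $N\ge4$ arbitrary positive masses. We prove that, for every negative energy and every angular momentum, zero included, every pure braid modulo full rotations is realized by collision-free solutions that are periodic up to a rotation. A single compact invariant set contains solutions of all these types, together with solutions that follow any prescribed bi-infinite word in the generators. When the angular momentum is left free, every pure braid is realized by a solution that is periodic in the inertial frame. The solutions shadow motions with collisions at prescribed times, built from minimizers of a convex action. Each collision is replaced by an encounter of one body with a tight binary, during which the three bodies pass many times near Euler's triple collision.
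\end{abstract}

\centerline{\bf\large List of symbols}
\begin{center}
\begin{tabular}{l|l}
$\mathcal X$, $\mathcal S$ & collision-free configurations, and their shapes\\
$\mathcal M(E,J)$ & reduced level set of energy and angular momentum\\
$D_K$, $\mathcal G$ & full twist of the block $K$, set of letters\\
$(\Sigma,\theta,h)$ & data of a binary collision\\
$\mathcal T$, $\varphi$, $\delta$ & tidal coefficient, frame, deflection at a pin\\
$j$ & angular momentum of a group of three bodies\\
$r,\vartheta,\chi=x+\ii y$ & size, orientation and shape near Euler's configuration\\
$\xi$, $\phi$ & transversal amplitude, phase of a bounce\\
$H,\Theta$ & energy and direction of a body leaving a binary\\
$\bb=(G,\varpi)$ & angular momentum and apsidal angle of the binary
\end{tabular}
\end{center}

\section{Introduction}

Periodic solutions of the $N$-body problem with prescribed topology have been sought since Poincar\'e's note \cite{poincare}. We consider $N$ point masses in the plane $\C$, with center of mass at the origin, that obey
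\[
\ddot q_k=\sum_{l\ne k}m_l\frac{q_l-q_k}{|q_l-q_k|^3}.
\]
The fundamental group of the space $\mathcal X$ of collision-free configurations is the pure braid group $P_N$. The quotient of $\mathcal X$ by rotations and dilations is the shape space $\mathcal S$, and $\pi_1(\mathcal S)$ is $P_N$ modulo its center. Let $\mathcal M(E,J)$ be the set of collision-free states with energy $E$ and angular momentum $J$, modulo rotations. A periodic orbit in $\mathcal M(E,J)$ is a solution with $q(t+T)=e^{\ii\Phi}q(t)$. It can exist only if $E<0$, and it defines a loop in $\mathcal S$.

For strong forces collisions have infinite action, and most homotopy classes contain a minimizer \cite{poincare,moore,mont98,LXZ}. For Newton's law minimizers tend to collide \cite{gordon}. Fusco, Gronchi and Negrini \cite{FGN} combined topological constraints with the symmetry of the Platonic polyhedra and found collision-free minimizers in a finite list of classes. They conjectured that only finitely many classes have such minimizers, and they also considered constraints given by non-periodic sequences. This leaves open which classes contain solutions, minimizing or not. We address that problem in the plane, where the topology is present without any symmetry.

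\medskip\noindent(Q)\quad{\em Given the masses, $E<0$ and $J$, does every free homotopy class of loops in $\mathcal S$ contain a periodic orbit of $\mathcal M(E,J)$?}

\medskip
Moeckel and Montgomery \cite{MM} answered yes for three nearly equal masses and small $J\ne0$, and left open the cases of zero and of large angular momentum. For $N\ge4$ special families of braids are known, coming from choreographies \cite{yu,KKS} and from cabling \cite{FG}. Whether every braid occurs, even with no condition on $E$ and $J$, is the third of Montgomery's four open questions \cite{book}.

Label the bodies so that $m_1\ge\dots\ge m_N$. A {\em block} is a set $K=[k,l]$ of consecutive labels, $k<l$. Its bodies are {\em ordered along} the direction $\varphi$ if $\re(e^{-\ii\varphi}q_k)$ increases with $k$. We base $P_N$ at the configurations ordered along $0$, and write $D_K$ for one full turn of the block $K$ about its own center. The {\em letters} are the elements of
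\[
\mathcal G=\{1\}\cup\{D_K^{\pm1}:K\ne[1,N]\}.
\]
They generate $\pi_1(\mathcal S)$, see Section~\ref{sec:top}.

\begin{theorem}\label{main}
Let $N\ge4$. For all positive masses, all $E<0$ and all $J\in\R$ there is a compact invariant set $\Lambda\subset\mathcal M(E,J)$ with the following properties.
\begin{itemize}
\item[(i)] Every free homotopy class of loops in $\mathcal S$ contains a periodic orbit of $\Lambda$.
\item[(ii)] There are $C>0$ and a compact subset $\mathcal K$ of the universal cover of $\mathcal S$ with the following property. For every sequence $(\gamma_k)_{k\in\Z}$ in $\pi_1(\mathcal S)$ with $\gamma_k^{-1}\gamma_{k+1}\in\mathcal G$ there are an orbit of $\Lambda$, a lift $\tilde q$ of its shape curve and times $t_k$ such that $C^{-1}\le t_{k+1}-t_k\le C$ and $\tilde q(t_k)\in\gamma_k\mathcal K$.
\end{itemize}
One can choose $\Lambda$ so that all its orbits reach any prescribed size. Hence each class contains infinitely many periodic orbits of $\mathcal M(E,J)$.
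\end{theorem}

The hypothesis $N\ge4$ is necessary. For three bodies with $J^2|E|$ large, Hill's region keeps one pair together and excludes most classes. Solutions that are periodic in the inertial frame, in every class of loops of $\mathcal X$, are obtained in Theorem~\ref{inertial}.

In the proof one pair of bodies always forms a tight binary. A third body that falls on it can be sent back with another energy and in another direction, or be exchanged with one of its members. Seen from afar this is a collision at a prescribed time with no matching conditions. Motions with such collisions, which we call skeletons, are flexible enough to draw any braid.

Several ingredients have earlier sources. Shadowing of collision orbits goes back to Poincar\'e's second species, see \cite{BM}. A binary serves as a clock in the work of Sitnikov and Alekseev \cite{moser}. Passage near triple collision with small angular momentum is Moeckel's mechanism \cite{moeckel}, also used in \cite{MM}. Our basic arcs resemble the quarters of Schubart's orbit, constructed variationally in \cite{vent,shiba}.

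Section~\ref{sec:ex} gives the three-body building blocks. In Section~\ref{sec:skel} we construct a skeleton for every word. In Section~\ref{sec:coll} we remove its collisions and prove Theorem~\ref{main}. Section~\ref{sec:compl} contains complements and open questions.

\section{An example of skeleton}\label{sec:ex}

We use the Levi-Civita regularization in the following form. Suppose that exactly one pair collides at a given time. On either side of that time the solution is determined by its {\em collision data} $(\Sigma,\theta,h)$, and depends analytically on them. Here $\Sigma$ is the state of the system with the pair merged into one body at its center of mass, $\theta$ is the limiting direction of the vector joining the pair, and $h$ is the limit of its Kepler energy. Such vectors are always oriented from the lower to the higher label.

Take three bodies $a,b,c$ with any masses. Put $z_1=q_b-q_a$, $z_2=q_c-q_b$ and $z_3=z_1+z_2$. The Lagrangian is
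\[
\tfrac12\bigl(\alpha_1|\dot z_1|^2+2\gamma\re(\dot z_1\dot{\bar z}_2)+\alpha_2|\dot z_2|^2\bigr)+\sum_{l=1}^3\frac{\kappa_l}{|z_l|},
\]
with positive coefficients and $\alpha_1\alpha_2>\gamma^2$. On a {\em Kepler arc} one of $z_1,z_2$ is identically zero: that pair is merged and its term in the potential is dropped. A {\em transfer arc} is a solution that begins with the ejection of one of these two pairs and ends with the collision of the other. At each end of an arc exactly one of $z_1,z_2$ is nonzero, and we call it the {\em end value}. Two arcs are joined when their end values and the conjugate momenta agree.

We define two collinear motions by minimizing over real $z_1,z_2\ge0$ of class $H^1$.
\begin{itemize}
\item The {\em link} minimizes the action on $[0,5]$, with $z_1=0$ on $[0,2]$ and $z_2=0$ on $[3,5]$.
\item The {\em entry} minimizes the action on $[2,5]$ plus $W_0(z_2(2))$, with $z_1(2)=0$ and $z_2=0$ on $[3,5]$.
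\end{itemize}
Here $W_\theta(Z)=-C\sqrt{|Z|}\cos\frac12(\arg Z-\theta)$. The constant is chosen so that $\nabla W_\theta$ is the momentum of the incoming parabolic Kepler orbit through $Z$ with asymptotic direction $\theta$. We continue the entry by this orbit for $t<2$. Both functionals are coercive and strictly convex, so the minimizers exist.

\begin{lemma}\label{lem:arcs}
The link and the entry consist of collision-free Kepler arcs and of a transfer arc on $[2,3]$. For $(Z,Z')$ near the end values of one of the finite arcs there is a unique nearby arc of the same kind and duration with end values $(Z,Z')$. Its action is an analytic function of $(|Z|,|Z'|,\arg Z'-\arg Z)$ with positive definite Hessian.
\end{lemma}

\begin{proof}
Write $g_l$ for the minimizing $z_l$. Suppose that $g_l$ vanishes at a time $t_0$ where it is not required to. Then $g_l^2\le C|t-t_0|$, so $\int g_l^{-2}=\infty$, and increasing $g_l$ near $t_0$ lowers the action. This proves the first assertion.

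The momenta $p_1=\alpha_1\dot g_1+\gamma\dot g_2$ and $p_2=\gamma\dot g_1+\alpha_2\dot g_2$ are strictly decreasing for $t>2$ and $t<3$ respectively. Moreover $p_1(5)=0$, while $p_2(0)=0$ for the link and $p_2(2)<0$ for the entry. Hence $p_1>0>p_2$ on the transfer arc, and therefore $\dot g_1>0>\dot g_2$.

Consider a Jacobi field that preserves the two collisions. It is $O(t^{2/3})$ in the colliding vector and its derivative is $O(t^{-1/3})$, where $t$ is the time from the collision. Its real and imaginary parts decouple. On the real part the second variation is positive by convexity. On the imaginary part $(y_1,y_2)$, with $y_3=y_1+y_2$, it is
\[
\mathcal Q=\int_2^3\Bigl(\alpha_1\dot y_1^2+2\gamma\dot y_1\dot y_2+\alpha_2\dot y_2^2-\sum_l\kappa_l\frac{y_l^2}{g_l^3}\Bigr)dt .
\]
For $l=1,2$ put $c_l=\dot y_l/\dot g_l$ and $\dot w_l=\dot g_lc_l^2$, with $w_1(2)=w_2(3)=0$. Put also $w_3=w_1+w_2$. The Cauchy--Schwarz inequality gives $y_l^2\le g_lw_l$ for $l=1,2,3$. Multiplying the equations of motion by $(w_1,w_2)$ and integrating, we get
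\[
\int\sum_l\kappa_l\frac{w_l}{g_l^2}=\int(p_1\dot w_1+p_2\dot w_2)-p_1(3)w_1(3)+p_2(2)w_2(2).
\]
It follows that
\[
\mathcal Q-p_1(3)\frac{y_1(3)^2}{g_1(3)}+p_2(2)\frac{y_2(2)^2}{g_2(2)}\ \ge\ \gamma\int|\dot g_1\dot g_2|(c_1-c_2)^2 .
\]
The left side is the second variation with the end values written in polar coordinates. It vanishes only if $c_1=c_2$ is constant, that is for an infinitesimal rotation. In particular no nonzero Jacobi field has zero end values, and the implicit function theorem gives the nearby arcs.

On a Kepler arc the radial part is again convex. The angular part is a positive multiple of $\int g^2\dot c^{\,2}$, where $c=y/g$.
\end{proof}

For small $j$, subtract from the action of the link $j$ times its total angle. The resulting function has a nondegenerate critical point modulo rotations. It is a link with angular momentum $j$ and zero radial velocity at both ends. It turns through an angle $\varrho(j)$, with $\varrho(0)=0$ and $\varrho'(0)>0$. Reflection combined with time reversal extends it to a motion that is periodic up to a rotation, which we call a {\em chain}. This is our first skeleton.

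\begin{lemma}\label{lem:passage}
Fix $\eta>0$ and a compact interval. Choose which of $a,c$ arrives from infinity and which leaves. For $\delta$ in the interval there is a motion, depending continuously on $\delta$, made of an incoming parabolic Kepler arc, finitely many transfer and Kepler arcs, and an outgoing parabolic Kepler arc. We call it a {\em passage}. It has the following properties.
\begin{itemize}
\item[(i)] The directions of the nonzero vectors $z_l$ vary by less than $\eta$ on any two consecutive arcs. Their total change is $\delta$.
\item[(ii)] It is nondegenerate when the junction times and the two asymptotic directions are fixed.
\item[(iii)] Each transfer arc is adjacent to a piece of a Kepler arc twice as long, and these pieces are disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
The Hessian of $W_\theta$ in $(|Z|,\arg Z-\theta)$ is positive definite on the ray $\arg Z=\theta$. So the entry, like the link, can be continued to small $j$ with zero radial velocity at its finite end. The same holds with $a$ and $c$ interchanged.

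Join an entry, $\nu$ links of the chain and a reflected and reversed entry, all with the same $j$. The two entries are scaled so that the end values match. The parity of $\nu$ decides which body leaves. The total angle is $\nu\varrho(j)+O(j)$. For $\nu$ large it takes every prescribed value $\delta$ with $j=O(1/\nu)$. This gives (i) and (iii). The Hessians of all the pieces remain positive definite, which gives (ii).
\end{proof}

\section{Skeletons and braids}\label{sec:skel}

A {\em skeleton} is a motion of the $N$ bodies, periodic up to a rotation, divided by {\em events} into {\em arcs}. On each arc one block other than $[1,N]$, the {\em core}, is merged into one body, and the resulting system solves Newton's equations without collisions.

At an event the core absorbs a body with an adjacent label in a binary collision, or emits its first or last body in a binary ejection, or does both at the same instant. An event of the last kind is a {\em pin}. The state $\Sigma$ of the system with the enlarged block merged is continuous at an event. The directions $\theta^\pm$ and energies $h^\pm$ of the colliding pair are not constrained.

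Fix the angular momentum and the durations of the arcs. Take as unknowns the collision data of the events, modulo rotations. Integrate from each event to the middle of the adjacent arcs, and compare the reduced states there. This defines the {\em shooting map}, an analytic map between spaces of equal dimension whose zeros are skeletons.

A family of skeletons is {\em uniform} if two conditions hold. Its arcs and events range, up to rotations, in compact families. The derivative of the shooting map has an inverse that is bounded in the maximum norm by a common constant. Each equation involves only two consecutive events, so the implicit function theorem applies to all members of a uniform family with the same constants.

\subsection{Characterizing the topology of a skeleton}\label{sec:top}

In terms of the standard generators $A_{kl}$ of $P_N$ one has
\[
D_{[k,l]}=D_{[k,l-1]}A_{kl}A_{k+1,l}\cdots A_{l-1,l},\qquad D_{[k,k]}=1 .
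\]
By descending induction on $k$ the twists generate $P_N$. Since $D_{[1,N]}$ generates the center, $\mathcal G$ generates $\pi_1(\mathcal S)$.

Let $q_*$ be the position of the core. The {\em tidal coefficient} is
\[
\mathcal T=\sum_{k\notin\text{core}}m_k\frac{(q_k-q_*)^2}{|q_k-q_*|^5}.
\]
All our skeletons have $\mathcal T\ne0$ and carry a {\em frame}. This is a real function $\varphi$, continuous on each arc, such that $e^{2\ii\varphi}=\mathcal T/|\mathcal T|$ and $\varphi\equiv\theta\pmod{2\pi}$ at each collision. Its jump at an event other than a pin will be small. Its jump $\delta$ at a pin is the {\em deflection}. An arc may also be {\em marked} with a power of $D_K$, where $K$ is a block contained in its core.

These data define a loop in $\mathcal S$. Replace the core by a very small configuration of its bodies, ordered along $\varphi(t)$, and on a marked arc let these bodies perform the indicated twist. Just before and just after an event, the enlarged block is small and ordered along $\varphi$. Join the two configurations by a segment, after a rigid rotation through $\delta$ if the event is a pin.

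The configurations ordered along a given direction form a convex set. Therefore the loop is well defined up to homotopy. For the same reason its class does not change when the motion of a small block is replaced by another small motion ordered along the same moving direction.

\subsection{Results on the existence of skeletons}

We describe two operations that together lower the size of the cores by one.

\begin{lemma}\label{lem:exc}
In a uniform family, suppose that the arcs with the largest cores have cores of at least three bodies, begin with an absorption and end with an emission. Divide these arcs into intervals of length at most $\tau$ and bounded away from zero. For each interval choose the first or the last body of the core.

If $\tau$ is small, there is a nearby uniform family in which each interval is an {\em excursion}: the chosen body is emitted at its beginning and returns at its end. All endpoints of the intervals are pins. As $\tau\to0$, the directions and the frames of the excursions converge uniformly to the old frame.
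\end{lemma}

\begin{proof}
Consider an interval of length $d$ and a state $\Sigma$ at its beginning. Let $z$ join the chosen body and the rest of the core. Measure $z$ in units $d^{2/3}$ and time in units $d$. Then $z$ solves Kepler's equation with a perturbation $O(d^2)$, which is analytic in $d^{1/3}$ and $\Sigma$ in regularized variables.

We seek ejection data such that the next pericenter occurs at the end of the interval, with zero angular momentum. The first condition determines the scaled energy, by Kepler's third law. The leading term of the torque on $z$ is a positive multiple of $|z|^2\im(\mathcal Te^{-2\ii\theta})$. So the second condition, divided by $d^2$, reads
\[
\im(\mathcal Te^{-2\ii\theta})=O(d^{1/3}).
\]
There is thus a unique nondegenerate solution with $\theta$ near $\varphi$, analytic in $\Sigma$.

Splitting the core changes the accelerations of its center of mass and of the other bodies by $O(|z|^2)=O(d^{4/3})$. The map from $\Sigma$ to the final state therefore differs from the merged flow by $O(d^{7/3})$ in $C^1$. Over a whole arc the difference is $O(\tau^{4/3})$. After the data of the excursions are eliminated, the new shooting map is a small $C^1$ perturbation of the old one, and the implicit function theorem applies.

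On an excursion the chosen body dominates the tidal coefficient of the new core. This gives the new frame.
\end{proof}

\begin{lemma}\label{lem:ins}
In a uniform family, suppose that all events are pins, with bounded deflections, and that all cores have $m\ge3$ bodies. For a pin with enlarged block $K$ and deflection $\delta$, take a passage with total angle $\delta$ for the three bodies formed by the first body of $K$, the merged interior of $K$, and the last body of $K$. The arriving and leaving bodies are those of the pin.

For small $\eps$ there is a nearby uniform family in which each pin is replaced by a perturbation of its passage, scaled by $\eps$ in length and by $\eps^{3/2}$ in time. The parabolic arcs become parts of the old arcs. The class of the loop is unchanged.
\end{lemma}

\begin{proof}
Use scaled relative coordinates inside the passages. At the first event of a passage write the relative position of the arriving body as $\eps Z=\mathsf w^2$. Its Levi-Civita velocity $\mathsf w'$ is determined by its Kepler energy $h^-$ and by the angle $\theta^-=2\arg(-\mathsf w')$. Take $(Z,\theta^-,h^-)$ as unknowns, and proceed in the same way at the last event.

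The shooting map is now analytic in $\sqrt\eps$, up to $\eps=0$. At $\eps=0$ the pair $(\theta^\pm,h^\pm)$ gives the collision data of the adjacent old arc. At the same time the scaled relative state lies on the parabolic orbit through $Z$ with asymptotic direction $\theta^\pm$. The state with $K$ merged is constant through the passage.

So at $\eps=0$ the system is block triangular. One block is the old shooting map. The others are the equations of the isolated passages with given $\theta^\pm$, which are nondegenerate by Lemma~\ref{lem:passage}(ii). The implicit function theorem applies.

Near a passage the tidal coefficient is dominated by one or two bodies of $K$, which are nearly aligned with the core. Elsewhere it converges to the old one. Hence the frame persists, and it turns by $\delta+o(1)$ across the passage. Since $K$ stays ordered along the frame, the class of the loop is the same.
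\end{proof}

\begin{proposition}\label{prop:skel}
For every $\eta>0$ there is a uniform family of skeletons with zero angular momentum, one for each periodic word in $\mathcal G$, with the following properties.
\begin{itemize}
\item[(i)] The skeleton has one {\em cell} of bounded duration for each letter, and its loop represents the word.
\item[(ii)] All cores are pairs and all events are pins. The frame varies by less than $\eta$ on each arc. Each deflection is within $\eta$ of $0$ or $\pm2\pi$.
\item[(iii)] The pins are divided into {\em runs} of consecutive pins, joined by excursions within one triple. The number of pins in a run is bounded and divisible by $4$. At most one of them has deflection near $\pm2\pi$.
\item[(iv)] The arcs are divided into {\em groups} of boundedly many consecutive arcs with the same core. The arcs of a group can be given signs so that the signed sum of their durations is zero.
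\end{itemize}
\end{proposition}

\begin{proof}
Start from the chain with $j=0$ for the three bodies $1$, $[2,N-1]$, $N$. Use one period of it as a cell. A cell contains Kepler arcs with cores $[1,N-1]$ and $[2,N]$. One of these contains the block of the given letter, and we mark it with the letter. The loop then represents the word.

By Lemma~\ref{lem:arcs} the reduced equations are those for a critical point of a function of the moduli of the end values. Its Hessian is cyclic tridiagonal, bounded and uniformly positive definite. The entries of the inverse therefore decay exponentially with the cyclic distance from the diagonal, uniformly in the length of the word. So this family is uniform.

Apply Lemma~\ref{lem:exc} to the largest cores. If a divided arc is marked with $D_K^{\pm1}$ and $K$ is its core, add $\pm2\pi$ to the deflection of one new pin. If $K$ is smaller, choose one excursion whose core contains $K$ and pass the mark to it. The class of the loop does not change, and now all events are pins.

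If the cores have at least three bodies, apply Lemma~\ref{lem:ins} and then Lemma~\ref{lem:exc} again. After finitely many steps all cores are pairs. Every arc is then an excursion, or a transfer arc of the last passages inserted (of the chain, if $N=4$). Thus (ii) holds if those passages are straight enough and the last $\tau$ is small.

For (iii) and (iv) we choose the last subdivision as follows. Next to each transfer arc, use Lemma~\ref{lem:passage}(iii) to reserve an interval of the same duration. Fill it with excursions having the core of the transfer arc. Together with the transfer arc these form a group. Divide the remaining time into groups of two or three excursions, with durations in the ratio $1:1$ or $1:2:1$. The pins of one divided arc form a run, and we adjust their number to be divisible by $4$.
\end{proof}

\section{Collisions}\label{sec:coll}

At each pin of Proposition~\ref{prop:skel} three consecutive bodies meet. In the first three subsections we study these bodies alone. We call them $a,b,c$, so that $m_a\ge m_b\ge m_c$. Their energy is $-1$ unless stated otherwise, and their angular momentum is $j$.

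\subsection{Triple collisions}

Let $\mathsf e$ be Euler's configuration with order $a,b,c$, normalized in the mass metric. Let $\mathsf f$ be a real unit configuration orthogonal to it. Write
\[
q=re^{\ii\vartheta}\frac{\mathsf e+\chi\mathsf f}{\sqrt{1+|\chi|^2}},\qquad\chi=x+\ii y .
\]
The potential is $U(\chi)/r$, where
\[
U=U_0\bigl[1+(\beta+\tfrac32)x^2-\tfrac12\beta y^2+O(|\chi|^3)\bigr].
\]
Here $U_0$ and $(1+\beta)U_0$ are the nonzero eigenvalues of the map $(u_k)\mapsto\bigl(\sum_lm_l(u_k-u_l)/|\mathsf e_k-\mathsf e_l|^3\bigr)$.

We claim that $\beta\ge7/16$. Scale $\mathsf e$ so that its two gaps $g,g'$ have sum $1$, and let $\mu$ be the eigenvalue of $\mathsf e$ at this scale. Euler's equations are
\[
\mu=\frac{m_a+m_b}{g^3}-m_c\frac{1+g'}{g'^2}=\frac{m_b+m_c}{g'^3}-m_a\frac{1+g}{g^2}.
\]
Since $m_a\ge m_c$, they force $g\ge1/2$, and they give $\mu\le2m_a/g^3$. Taking the trace of the map gives
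\[
\beta\mu=m_a\frac{1+g+g^2}{g^2}+m_c\frac{1+g'+g'^2}{g'^2}.
\]
So $\beta\ge g(1+g+g^2)/2\ge7/16$.

Consider a {\em leg}, that is a piece of solution with $r$ monotone and with $\chi$, $\chi'$, $r$ and $w=j/\sqrt r$ small. The prime denotes $d/d\ln r$. With $v=\sqrt r\,\dot r$ the equations are
\begin{gather}
\chi''+\tfrac12\chi'=(\beta+\tfrac32)x-\tfrac{\ii}2\beta y+F,\qquad
\vartheta'=\frac wv-\frac{\im(\bar\chi\chi')}{1+|\chi|^2},\label{leg}\\
v^2\Bigl(1+\frac{|\chi'|^2}{(1+|\chi|^2)^2}\Bigr)=2U-w^2-2r .\label{energy}
\end{gather}
The term $F$ is analytic in $(\chi,\chi',r,w)$. The collinear exponents are $\lambda>1$ and $-\frac12-\lambda$, where $\lambda^2+\lambda/2=\beta+3/2$. The transversal exponents are $-\frac14\pm\ii\omega$, where $\omega^2=\beta/2-1/16>0$.

Let $X=(X_+,X_-,Y)$ be the corresponding eigencoordinates. We normalize $y=\re Y$, with exponent $-\frac14+\ii\omega$ on outgoing legs and $-\frac14-\ii\omega$ on incoming legs. The homographic solutions $X=0$ and the collinear problem $Y=w=0$ are invariant. Hence the nonlinear terms, and their $Y$ component, satisfy
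\begin{equation}\label{Fest}
|F|\le C|X|(|X|+r+|w|),\qquad |F_Y|\le C|Y|(|X|+r+|w|)+C|w||X| .
\end{equation}

Fix a small $r_0$. The collinear ejection orbits near the homothetic one are parametrized by $u=X_+(r_0)$. Along such an orbit, a transversal Jacobi field with $j=0$ behaves like $y\simeq\re(\xi r^{-1/4+\ii\omega})$ as $r\to0$. We call $\xi\in\C$ its {\em amplitude}. Collision orbits are treated in the same way, with $-\omega$ in place of $\omega$. Areas in the $\xi$ plane are measured by the symplectic form, which is $v_0\omega$ times the Euclidean one, where $v_0=\sqrt{2U_0}$.

We first study the linearization along Euler's parabolic solution with $j>0$. Take $f=\vartheta\in(0,2\pi)$ as independent variable, and put $d=1-\cos f$. With primes now denoting $d/df$, the equations are (see \cite{MS})
\begin{equation}\label{lin}
x''-2y'=\frac{3+2\beta}d\,x,\qquad y''+2x'=-\frac\beta d\,y .
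\end{equation}
At $f=0$ the solutions behave like $x\sim f^p$, $x\sim f^{1-p}$ or $y\sim f^{1/2\pm2\ii\omega}$, where $p=2\lambda+1>3$. We call the first one {\em recessive}. Nondegeneracy conditions of the following kind appear as hypotheses, supported numerically, in \cite{MSS,HO}.

\begin{lemma}\label{lem:nondeg}
A nonzero solution of \eqref{lin} that is recessive at $0$ is unbounded at $2\pi$.
\end{lemma}

\begin{proof}
Put $V=-y$ and $P=y'+2x$, and let $A=(3+2\beta)/d$ and $B=\beta/d$. Then
\[
x''=(A-4)x+2P,\qquad V'=2x-P,\qquad P'=BV .
\]
The form $\Omega=x'\tilde x-x\tilde x'+V\tilde P-P\tilde V$ is constant on pairs of solutions. It vanishes if one solution is bounded at $2\pi$ and the other is recessive there. Pair the given solution with its mirror image $(x,-V,P)(2\pi-f)$. We see that it suffices to prove
\begin{equation}\label{goal}
xx'+VP>0\quad\text{at }f=\pi .
\end{equation}

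For $\beta=0$ the system has the solutions
\begin{gather*}
(x_1,V_1,P_1)=(d\sin f,\ d^2,\ 0),\\
(x_2,V_2,P_2)=(-d\cos f,\ -(1+d)\sin f,\ 1).
\end{gather*}
Normalize the recessive solution by $x\sim f^p$. Then $V$, $V'$ and $P$ are positive near $0$. Eliminating $x$ we find
\[
V'''+(4-3/d)V'=B\bigl(V'+V\cot\tfrac f2\bigr)+AP .
\]
The operator on the left, acting on $V'$, annihilates $x_1$, which is positive on $(0,\pi)$. So $V'/x_1$ increases as long as $V$, $V'$ and $P$ are positive. It follows that $V$, $V'$, $P$ and $x$ are positive on $(0,\pi)$, and that $V/V_1$ increases.

If $\beta\ge3$, then $A>4$. So $x''>0$ and $x'>0$, and \eqref{goal} holds.

Let $\beta<3$. The derivative of the pairing of $(x,V,P)$ with $(x_k,V_k,P_k)$ is $B(2xx_k-VV_k)$. Integrate it over $(0,\pi)$, use $2x=V'+P$, and integrate by parts. At $f=\pi$ we obtain
\begin{align*}
4P-2x&=\beta\int_0^\pi V\bigl(1-\beta\cot^2\tfrac f2\bigr)\,df,\\
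2x'+V&=\beta V(\pi)+\beta(1+\beta)\int_0^\pi V\cot\tfrac f2\,df .
\end{align*}
The second quantity is positive. In the first integral the weight changes sign once, from negative to positive, and its integral against $V_1$ is $\frac\pi2(3-\beta)>0$. Since $V/V_1$ increases, the first quantity is positive too. Now \eqref{goal} follows from
\[
2(xx'+VP)=x(2x'+V)+V(2P-x).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bounce}
(i) For small $\zeta^-\in\C$ there is a solution with zero energy and $j=1$, near Euler's parabolic solution, such that as $t\to\pm\infty$
\[
x=O(r^{-1/2}),\qquad y=\re(\zeta^\pm r^{-1/4\pm\ii\omega})+O(r^{-1/2}).
\]
The map $Q:\zeta^-\mapsto\zeta^+$ is analytic, fixes $0$, and preserves area and orientation. The total change of $\vartheta$ is $2\pi+\Delta(\zeta^-)$, where
\begin{equation}\label{Delta}
\Delta=-v_0\omega^2\bigl(|\zeta^-|^2+|\zeta^+|^2\bigr)+O(|\zeta^-|^3).
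\end{equation}

(ii) Let $j>0$ be small and put $\phi=-2\omega\ln j$. For small $\xi,u^-,u^+$ there is a collision-free solution of energy $-1$ that enters and leaves the region $r\le r_0$, with $\chi$ small throughout. We call it a {\em bounce}. It depends continuously on the parameters. The following statements hold up to errors that tend to $0$ with $j$, uniformly in $C^1$ with respect to $(\xi,u^\pm)$.
\begin{itemize}
\item Its collinear variables at the two ends are those of the collision orbit $u^-$ and of the ejection orbit $u^+$.
\item Its transversal variables there, divided by $\sqrt j$, are those of the Jacobi fields with amplitudes $\xi$ and $e^{\ii\phi}Q(e^{\ii\phi}\xi)$.
\item The change of $\vartheta$ is $2\pi+\Delta(e^{\ii\phi}\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
We solve a boundary value problem of Shilnikov type \cite{shil} on each leg. Fix a small $w_0$ and consider $r_1\le r\le r_0$, where $r_1=j^2/w_0^2$. Put $A=(r/r_1)^{-1/4}$ and $B=r/r_0$, so that $w=w_0A^2$. Prescribe small values of $X_+(r_0)$, $X_-(r_1)$ and $Y(r_1)$.

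By \eqref{Fest} and $\lambda>1$, the variation of constants operator is a contraction on a small ball for the norm
\[
\sup\frac{|X_+|+|X_-|}{A+B}+\sup\frac{|Y|}A,
\]
uniformly in $j$. The same is true for complexified data. The solution is thus analytic in the data, and by Cauchy's estimates uniform convergence will imply convergence of derivatives.

By \eqref{leg} and \eqref{Fest}, the functions $\vartheta$ and $(r/r_1)^{1/4\mp\ii\omega}Y$ have derivatives $O(A+B)$ with respect to $\ln r$. So they are almost constant on the part of the leg where $r/r_1$ and $r_0/r$ are both large. On the two remaining parts we let $j\to0$ in the integral equations, by dominated convergence.
\begin{itemize}
\item In the variable $r/j^2$ the solution converges to a solution with zero energy, $j=1$ and $X=O(A)$. Its nonlinear terms are $O(A^2)$, so it has the asymptotic form in (i).
\item For $r$ of order one the collinear part converges to the orbit with $u=X_+(r_0)$. Here the term $w|X|$ in \eqref{Fest} is $o(A)$. So $Y/\sqrt j$ is asymptotic to a Jacobi field along that orbit.
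\end{itemize}
The almost constant function above identifies the amplitudes. We have $j^{\mp2\ii\omega}=e^{\pm\ii\phi}$. So $\zeta^-$ is $e^{\ii\phi}$ times the incoming amplitude, and the outgoing amplitude is $e^{\ii\phi}\zeta^+$.

It remains to join the two legs at $r=r_1$. After lengths are divided by $j^2$, this involves a flow over a bounded time, near Euler's parabolic solution, with energy $-j^2$. There are four equations for the six real data at $r_1$. We add two equations that prescribe $\zeta^-$; for $j>0$ we read it off at $r=\sqrt{r_0r_1}$. A vector in the kernel of the limiting linearized system gives a solution of \eqref{lin} that is recessive at $0$ and bounded at $2\pi$. It is zero by Lemma~\ref{lem:nondeg}. The implicit function theorem gives the solutions in (i) and (ii).

To compute $\Delta$ we use scaling. Let $p$ be the momentum. Along a family of solutions of zero energy the one-form
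\[
p\cdot dq-2\,d(q\cdot p)
\]
does not depend on time, since up to a constant factor it is the symplectic pairing with the Jacobi field of scaling. It vanishes in the direction of the flow, so we may evaluate it at fixed $r$. We have $q\cdot p=\sqrt r\,v$. By \eqref{energy}, as $r\to\infty$ the form equals
\[
d\vartheta+\sqrt r\,v\,\bigl[y'\,dy+d\bigl(y'^2+\tfrac12\beta y^2\bigr)\bigr]+o(1),
\]
where primes again denote $d/d\ln r$. Insert the asymptotic formulas and equate the values at $t=\pm\infty$. This gives
\[
d\Delta=-v_0\omega^2\,d\bigl(|\zeta^+|^2+|\zeta^-|^2\bigr)-\tfrac12v_0\omega\bigl[\im(\bar\zeta^+d\zeta^+)-\im(\bar\zeta^-d\zeta^-)\bigr].
\]
Taking the exterior derivative shows that $Q$ preserves area and orientation. The last bracket is then $O(|\zeta^-|^2)$, and \eqref{Delta} follows.
\end{proof}

Let $\Pi\in SL_2(\R)$ send the amplitude at the ejection to the amplitude at the collision along the homothetic orbit. A bounce followed by a homothetic arc acts on amplitudes by
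\[
M_\phi(\xi)=\Pi\bigl(e^{\ii\phi}Q(e^{\ii\phi}\xi)\bigr).
\]

\begin{lemma}\label{lem:window}
There is an open interval of values of $\phi$ on which $DM_\phi(0)$ is conjugate to a rotation by an angle $\alpha(\phi)$, with $\alpha'\ne0$ and $e^{\ii k\alpha}\ne1$ for $1\le k\le4$. Its invariant ellipse of unit area depends analytically on $\phi$ and is not constant.
\end{lemma}

\begin{proof}
Write $\Pi\xi=a_1\xi+b_1\bar\xi$ and $DQ(0)\xi=a_2\xi+b_2\bar\xi$, where $|a_k|^2-|b_k|^2=1$. The trace of $DM_\phi(0)$ is
\[
2\re\bigl(a_1a_2e^{2\ii\phi}+b_1\bar b_2\bigr).
\]
Since $|b_1b_2|<|a_1a_2|$, it crosses $0$ with nonzero derivative. We take the interval near such a crossing.

Along the homothetic orbit put $r=U_0\cosh^{-2}s$ and $y=\psi\cosh^{1/2}s$. The transversal equation becomes
\[
\psi_{ss}+\bigl(4\omega^2+\tfrac34\cosh^{-2}s\bigr)\psi=0 .
\]
The potential $\ell(\ell+1)\cosh^{-2}s$ is reflectionless only for integer $\ell$ \cite[\S25]{LL}, and here $\ell=1/2$. So $b_1\ne0$ and $|a_1a_2|>1$. The trace therefore leaves $[-2,2]$ for some $\phi$. If the invariant ellipse were constant on an interval, by analyticity it would be invariant for all $\phi$, which is impossible.
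\end{proof}

\subsection{Escape and capture}

Suppose that $c$ moves away from the pair $a,b$. The case where $a$ moves away from $b,c$ is analogous, and captures are obtained by reversing time.

Let $z$ and $Z$ be the Jacobi vectors of the pair and of the third body, and put $R=|Z|$. Let $H$ be the Kepler energy of $Z$ and $\Theta=\arg Z$. Let $G$ be the angular momentum of $z$, and let $\Theta+\varpi$ be the direction of its osculating apocenter. We call $\bb=(G,\varpi)$ the {\em binary state}. Collisions of the pair are regularized.

When $z$ is bounded, $R$ is large, and $\bb$ and $j$ are small, we have
\begin{equation}\label{far}
\begin{gathered}
\ddot R\le-C^{-1}R^{-2},\qquad|\dot H|\le CR^{-4}|\dot Z|,\qquad|\dot\Theta|\le C(|j|+|G|)R^{-2},\\
|\dot G|+|\dot\Theta+\dot\varpi|\le CR^{-3}|\bb| .
\end{gathered}
\end{equation}
The last bound follows from the equations for the angular momentum and the Laplace vector. Indeed the perturbing force on $z$ is $O(|z|R^{-3})$, the product $|z||\dot z|$ is bounded, and the collinear problem is invariant.

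Follow an outgoing solution from $R=R_0$ until $\dot R=0$, or forever if this does not happen. The first inequality gives $\int R^{-2}dt\le CR_0^{-1/2}$. Hence $H$, $\Theta$ and $\bb$ have {\em final values}, which are continuous functions of the initial state. By Gronwall's inequality the change of $\bb$ beyond $R_0$ is $O(R_0^{-1/2}(|\bb|+|j|))$.

Together with differentiability over finite times this has the following consequence. Suppose that a solution starts near the ejection orbit $u$, with a small transversal part of amplitude $\xi$. Then its final binary state is
\begin{equation}\label{Lmap}
\bb=L(u)\xi+o(|\xi|)+O(j),
\end{equation}
where $L(u)$ is a real linear map that depends continuously on $u$.

\begin{lemma}\label{lem:escape}
If $r_0$ is small, there is a small $u_*$ with the following properties.
\begin{itemize}
\item[(i)] On the ejection orbit $u_*$ only $a$ and $b$ collide. They stay at bounded distance, and $c$ escapes with final energy $H=0$. The function $H(u)$ changes sign at $u_*$ and has no other zero nearby.
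\item[(ii)] $L(u_*)$ preserves areas, where the area in the $\bb$ plane is $|dG\wedge d\varpi|$.
\item[(iii)] Let $\ell_k(\xi)$ be the linearized angular momentum of the pair at its $k$-th collision. The linear forms $\ell_k$ are nonzero, and they converge to the $G$ component of $L(u_*)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use two results of McGehee on the collinear problem. On a non-homothetic ejection orbit of zero energy, $v$ increases from $v_0$ to $+\infty$ \cite{mcg74}. At negative energy the parabolic escape orbits form an analytic hypersurface \cite{mcg73}.

Parametrize the ejection orbits on which the gap $ab$ is relatively shorter than in $\mathsf e$ by the number $\kappa>0$ with $|x|\sim\kappa r^\lambda$. As $\kappa\to\infty$ they converge, after scaling, to an ejection orbit of zero energy. This orbit never returns to Euler's shape, where $v^2\le v_0^2$. So $b$ and $c$ never collide on it, and $q_c$ is concave, increasing and comparable with both $r$ and $q_c-q_b$.

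If $\dot q_c\to0$, then $\dot q_c^2\le C/q_c$ and $r=O(t^{2/3})$. This contradicts $v\to\infty$. Thus $c$ escapes with positive speed, and the pair has negative limiting energy. By \eqref{far} such an escape is stable under perturbation.

Consider the set of $\kappa$ for which $\dot q_c\ge0$ at all times. We have shown that it contains a half-line. It is closed, because $\dot q_c\to-\infty$ at a collision of $b$ and $c$, and $q_c\to0$ at a triple collision. It contains no small $\kappa$, because the homothetic orbit turns back. Let $\kappa_*>0$ be the left end of its unbounded component.

On the orbit $\kappa_*$ the inequality $\ddot q_c\le-C^{-1}q_c^{-2}$ forces $q_c\to\infty$. Since the energy is negative, one gap stays bounded. It is the gap $ab$, for otherwise $\ddot q_c$ would be bounded away from zero. The final energy $H$ is not positive, by stability, so it is zero.

We have $H\ge0$ just to the right of $\kappa_*$, and $H<0$ at points accumulating at $\kappa_*$ from the left. By analyticity the zero is isolated, so $H$ changes sign. The corresponding $u_*$ tends to $0$ with $r_0$. This proves (i).

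Transversal Jacobi fields with $j=0$, modulo rotation, form a symplectic plane. In Jacobi variables the symplectic form is $dG\wedge d(\Theta+\varpi)+d(j-G)\wedge d\Theta=dG\wedge d\varpi$. This proves (ii).

At any collision we may give the pair an arbitrary angular momentum and the third body the opposite one. So $\ell_k\ne0$. The convergence follows from \eqref{far}.
\end{proof}

We call the kernels of the $\ell_k$ and of their limit, transported to the $\bb$ plane, the {\em exceptional lines}. There are countably many. Off these lines $\inf_k|\ell_k|>0$. The estimate \eqref{Lmap} holds uniformly at all pericenters of the pair. So a small perturbation whose binary state lies in a fixed non-exceptional direction, with $j=o(|\bb|)$, has no collision. At all but boundedly many pericenters the pair turns in the sense given by the sign of the final $G$.

\subsection{Visits}

A {\em visit} comes in near a capture orbit, makes $n$ bounces separated by nearly homothetic arcs, and leaves near an escape orbit. Either end body may arrive, and either may leave.

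At $u=0$ the curves of ejection and collision orbits cross transversally. Indeed a Jacobi field tangent to both solves $(r^2\dot x)^{\textstyle\cdot}=(2\beta+3)U_0x/r$ and vanishes at both ends, so it is zero by the maximum principle.

Fix $n$, and let $\xi$ be such that its first $n$ iterates under $M_\phi$ are small. For small $j$, Lemma~\ref{lem:bounce} and the implicit function theorem join $n$ bounces into a visit. It depends continuously on $(j,\xi,u^-,u^+)$, where $u^\pm$ belong to the first and the last leg. Denote its final values in the past and in the future by $H^\pm,\Theta^\pm,\bb^\pm$. As $j\to0$,
\begin{equation}\label{visit}
\begin{gathered}
H^\pm=H^\pm(u^\pm)+o(1),\\
\Theta^+-\Theta^-=2\pi n+\sum_{k=0}^{n-1}\Delta\bigl(e^{\ii\phi}M_\phi^k\xi\bigr)+o(1),\\
\bb^-=\sqrt j\,\bigl(L^-(u^-)\xi+o(1)\bigr),\qquad
\bb^+=\sqrt j\,\bigl(L^+(u^+)\Pi^{-1}M_\phi^n\xi+o(1)\bigr).
\end{gathered}
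\end{equation}

For $\phi$ in the interval of Lemma~\ref{lem:window}, Birkhoff's normal form \cite{SM} gives coordinates in which
\[
M_\phi(\xi)=e^{\ii(\alpha+\mathrm{const}\,|\xi|^2)}\xi+O(|\xi|^4).
\]
The coordinate change is analytic in $\phi$ and has area preserving linear part. Let $(I,\psi)$ be the enclosed area and the angle in these coordinates. If $I$ is of order $\rho^2$ and $n$ is of order $\rho^{-2}$, then after $n$ iterations
\begin{equation}\label{birk}
I_n=I(1+O(\rho)),\qquad\psi_n=\psi+n\alpha+O(1),\qquad\sum\Delta=-c(\phi)\,nI+O(\rho).
\end{equation}
Here $-c(\phi)I$ is the mean of the quadratic form in \eqref{Delta} over the invariant ellipse, so $c(\phi)>0$. The oscillating part of that form is negligible because $e^{2\ii\alpha}\ne1$.

Thus a visit can make one turn less than its number of bounces, and a slight change of $j$ controls $\psi_n$. We now arrange that consecutive visits fit together. We make the following choices, in order.

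\medskip\noindent{\em 1. Phases.}
For each triple $T$ choose two phases $\phi_{T,1}$ and $\phi_{T,2}$ in its interval. Consecutive visits will always have different {\em indices} $\iota\in\{1,2\}$. The maps $L^-(u_*^-)$ and $L^+(u_*^+)\Pi^{-1}$ send the invariant ellipse of unit area to an {\em entry} and an {\em exit} ellipse of unit area in the $\bb$ plane. By Lemma~\ref{lem:window}, for generic phases each exit ellipse differs from each entry ellipse of the other index that belongs to the same pair.

\medskip\noindent{\em 2. Areas.}
Distinct concentric ellipses of equal area cross transversally. Dilate the ellipses of $(T,\iota)$ so that their area is $a_{T,\iota}$, close to $1$. The directions of the crossing points move with the ratio of the two areas. So for generic areas every possible junction has two transversal crossings $\pm\bb$ off the exceptional lines. Either sign of $G$ is available.

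\medskip\noindent{\em 3. Angular momenta.}
For small $\sigma$ choose $j_{T,\iota}\in[\sigma,C\sigma]$ whose phase is $\phi_{T,\iota}$ modulo $2\pi$. We let $\sigma\to0$ along a sequence on which each $j_{T,\iota}/\sigma$ has a limit $\bar\jmath_{T,\iota}$.

\medskip\noindent{\em 4. Numbers of bounces.}
For small $\rho$ let $n_{T,\iota}$ be the integer part of
\[
\frac{2\pi\bar\jmath_{T,\iota}}{c(\phi_{T,\iota})\,a_{T,\iota}\,\rho^2}.
\]
We allow $n=n_{T,\iota}$ or $n=n_{T,\iota}+1$. We also allow the mirror image of a visit, which has $j<0$ and the opposite binary states.

\medskip
Consider a cyclic sequence of visits with alternating indices, in which the pair left by each visit is the pair met by the next. Choose one crossing point at each junction. Each visit has six unknowns $u^\pm,\phi,a,\psi^\pm$. They determine
\[
j=j_{T,\iota}\,e^{-(\phi-\phi_{T,\iota})/2\omega},
\]
and the amplitude $\xi$ with coordinates $I=a\rho^2/\bar\jmath_{T,\iota}$ and $\psi=\psi^-$.

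The unknown $\psi^+$ is auxiliary. Let $\hat\xi$ be the point with coordinates $(I_n,\psi^+)$, and put
\[
\hat\bb^+=\bb^++\sqrt j\,L^+(u^+)\Pi^{-1}(\hat\xi-M_\phi^n\xi).
\]
Let $k$ be the integer part of $n\alpha(\phi_{T,\iota})/2\pi$. Given small numbers $\mu_1$ for each visit and $\mu_2$ for each junction, we impose
\begin{align}
H^\pm&=0,\label{Va}\\
(\psi_n-\psi^+-2\pi k)/n&=0,\label{Vb}\\
\Theta^+-\Theta^--2\pi(n-1)-\mu_1&=0,\label{Vc}\\
\bigl(\hat\bb^+-\bb^-_{\rm next}-(0,\mu_2)\bigr)/(\rho\sqrt\sigma)&=0.\label{Vd}
\end{align}
The obvious signs are changed for mirror images. When \eqref{Vb} holds we have $\hat\bb^+=\bb^+$.

We say that a system satisfies the {\em face conditions} on a box if each equation takes opposite signs on the two faces that correspond to one unknown. By the Poincar\'e--Miranda theorem a continuous system with this property has a zero in the box.

\begin{lemma}\label{lem:visits}
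The constants $\rho,\sigma$, intervals for the unknowns, and a number $\eta>0$ can be chosen so that the following holds for every such cyclic sequence and all $|\mu_1|,|\mu_2|\le2\eta$. After a linear change of the two equations \eqref{Vd} at each junction, the system satisfies the face conditions, with a margin independent of the sequence. At its zeros the visits have no collisions. The angular momentum of the pair at each pericenter is bounded away from zero, and its sign is determined by the chosen crossing points.
\end{lemma}

\begin{proof}
Put $\mu_1=\mu_2=0$. Let $\sigma\to0$ and then $\rho\to0$. By \eqref{visit} and \eqref{birk}, the left sides of \eqref{Va}--\eqref{Vc} converge uniformly to
\[
H^\pm(u^\pm),\qquad\alpha(\phi)-\alpha(\phi_{T,\iota}),\qquad2\pi\Bigl(1-\frac{c(\phi)\,a}{c(\phi_{T,\iota})\,a_{T,\iota}}\Bigr).
\]
The left side of \eqref{Vd} converges to the difference of two points, on an exit and on an entry ellipse, parametrized by $\psi^+$ and $\psi^-_{\rm next}$. At the central values of $u^\pm,\phi,a$ these are the ellipses of step 2.

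Multiply \eqref{Vd} by the inverse of its Jacobian with respect to the two angles at the crossing point. Choose first small intervals for the angles, then much smaller ones for $a$ and $u^\pm$, and then much smaller ones for $\phi$. The limiting system satisfies the face conditions strictly.

Each condition involves one visit or two consecutive visits, and there are finitely many types. So we can fix $\rho$, then $\sigma$, and then $\eta\ll\rho\sqrt\sigma$, keeping a uniform margin. The last assertions follow from the remarks after Lemma~\ref{lem:escape}, because $j=o(\sqrt j)$.
\end{proof}

\subsection{Removing the pins}\label{sec:glue}

We now prove Theorem~\ref{main}. By scaling we may assume $E=-1$. Fix the visits and the number $\eta$ of Lemma~\ref{lem:visits}. Then fix the skeletons of Proposition~\ref{prop:skel} for this $\eta$.

We seek solutions near the skeletons with energy $-1/\eps$ and angular momentum $\sqrt\eps J$. Enlarging them by the factor $1/\eps$ gives the required integrals. All limits below are for $\eps\to0$, and are uniform in the word by compactness.

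\medskip\noindent{\em Step 1. Unknowns.}
To each pin we assign a visit with the same triple and the same arriving and leaving bodies. In a run, the index and the sign of $j$ follow the pattern
\[
(1,+),\ (2,+),\ (1,-),\ (2,-),\ \dots
\]
On each arc we choose the crossing point at which $G$ has the sign given by Proposition~\ref{prop:skel}(iv).

Let $P\eps^{3/2}$ be the Kepler period of the core of an arc at energy $-1/\eps$. To an arc of duration $d$ we assign an integer
\[
k=d/(P\eps^{3/2})+O(1),
\]
the number of pericenters of the pair on that arc. The bounded corrections are chosen in Step 5.

The unknowns at a pin are its collision data $(\Sigma,\theta^\pm,h^\pm)$, modulo rotations and with zero angular momentum, the six unknowns of its visit, and a small angle $\varsigma$.

Rotate the visit so that $\Theta^-=\theta^-+\varsigma$, and shrink it by the factor $\eps$. Put its state at the beginning of the first bounce in place of the merged triple in $\Sigma$. Correct one velocity in $\Sigma$ by $O(\sqrt\eps)$, and the relative velocities in the triple by a factor $1+O(\eps)$, so that the two integrals have the required values.

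\medskip\noindent{\em Step 2. Integration.}
Integrate Newton's equations from this state, regularizing the collisions of the pair. We describe the forward direction; the backward one is analogous.

Use at first the units of the visit. After the third body has gone far from the pair, stop when $\dot R=0$ or $R=\eps^{-1/2}$. The stopping time is continuous in the unknowns, because $\ddot R<0$. Up to this time the other bodies act on $Z$ and $z$ with forces $O(\eps^3R)$ and $O(\eps^3)$. Their total effect tends to zero. By \eqref{far}, the values $H,\Theta,\bb$ at the stopping time converge to the final values of the visit.

Now reset the state as follows.
\begin{itemize}
\item Rotate the triple so that $\arg Z=\theta^+$.
\item Put $R=\eps^{-1/2}$, and choose $\dot R>0$ so that $H=\eps h^+$. Keep the angular momentum of $Z$.
\item Rescale the orbit of the pair by a Kepler similarity, so as to restore the total energy.
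\end{itemize}
The reset is continuous in the unknowns. It is the identity if, before it,
\begin{equation}\label{reset}
H=\eps h^+,\qquad\Theta=\theta^+ .
\end{equation}
Indeed, at a stop with $\dot R=0$ we would have $H\le-C^{-1}\eps^{1/2}$.

Continue the integration up to the apocenter of the pair that follows its $\lfloor k/2\rfloor$-th pericenter. The backward integration from the next pin accounts for the remaining pericenters.

\medskip\noindent{\em Step 3. The limit.}
Return to the units of the skeleton. After the reset the third body is at distance $\sqrt\eps$ from the pair. It has energy $h^+$, direction $\theta^+$ and angular momentum $O(\sqrt\eps)$. The state with the triple merged is $\Sigma+o(1)$.

At distance $s$ from the pair, its finite size changes accelerations by $O(\eps^2s^{-4})$. The total effect on the energy is $O(\sqrt\eps)$. So the motion with the pair merged converges to the ejection solution with data $(\Sigma,\theta^+,h^+)$.

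In the units of the visit, the perturbation of the pair has time integral $O(\eps^{3/4})$ over the whole half-arc. Hence $G$, the apsidal direction and the scaled period are constant up to $o(1)$. The pair made only $O(\eps^{-3/4})$ revolutions before the reset. The integration therefore ends at the time $d/2+o(1)$.

\medskip\noindent{\em Step 4. The equations.}
At each pin we impose \eqref{reset}, its backward analogue, and \eqref{Vb}. The two angular equations are written as one for $\Theta^-$ and one for $\Theta^+-\Theta^-$, the latter with the number of turns in \eqref{Vc}.

In the middle of each arc we match the states with the pair merged, modulo a rotation. We omit one velocity component, which is determined by the angular momentum. After the same rotation we match $G$ and the apsidal direction, normalized as in \eqref{Vd}. In these last two equations we divide out the effect of the similarity on $G$, and we add the correction $\hat\bb^+-\bb^+$. Both modifications vanish when the other equations hold.

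By Steps 2 and 3 this continuous system converges uniformly to the system formed by
\begin{itemize}
\item the shooting map of the skeleton,
\item the equations $\varsigma=0$,
\item the equations \eqref{Va}--\eqref{Vd}.
\end{itemize}
Here $\mu_1$ is the deflection at the pin modulo $2\pi$, and $\mu_2$ is the angle between the collision directions at the two ends of the arc. Both are less than $2\eta$ in modulus on a small cube around the data of the skeleton.

Multiply the shooting map by the inverse of its derivative. By uniformity it then satisfies the face conditions on a small cube, with a uniform margin. Together with Lemma~\ref{lem:visits} this shows that the whole system satisfies the face conditions for all $\eps<\eps_0$, where $\eps_0$ does not depend on the word. So it has a zero.

At a zero no reset takes place. In the middle of each arc, equality of the angular momenta gives the omitted velocity. Equality of the energies then gives the apocenter distance of the pair. The pieces therefore form a solution that is periodic up to a rotation.

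This solution has no collisions. During the bounces the triple stays near Euler's shape. Near the visits the pair has nonzero angular momentum at each pericenter, by Lemma~\ref{lem:visits}. Elsewhere its angular momentum is close to the nonzero final value. All these bounds are uniform in the word.

\medskip\noindent{\em Step 5. The topology.}
During the bounces the triple is ordered along $\vartheta$. During capture and escape the third body is separated from the pair along the direction $\Theta$. At each pericenter the pair makes one turn, in the sense of its angular momentum.

By Section~\ref{sec:top}, the solution is thus homotopic to the loop of the skeleton with new deflections and marks. At a pin the multiple of $2\pi$ in the deflection is $\pm2\pi(n-1)$, with the sign of $j$. An arc with core $B$ is marked with $D_B^{\pm k+k_0}$, with the sign of $G$. The integer $k_0$ is determined by the two visits and the crossing point, and does not depend on $k$ or $\eps$.

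A twist of a triple commutes with the twists of its pairs, and it can be slid along the excursions of its run. A twist of a pair can be slid across the pins of its group. So only the total exponents in each run and in each group matter.

In a run the standard numbers $n_{T,\iota}$ give total exponent zero. If the skeleton has a deflection near $\pm2\pi$ in that run, we increase $n$ by one in one visit of the appropriate sign.

In a group the signed sum of the numbers $d/(P\eps^{3/2})$ is zero. So a bounded correction of one integer $k$ makes the total exponent equal to that of the mark of the skeleton, or to zero if there is no mark.

With these choices the solution represents the given word.

\medskip\noindent{\em Step 6. Conclusion.}
Fix $\eps<\eps_0$. The solutions just constructed, enlarged by $1/\eps$, lie in a compact subset of $\mathcal M(-1,J)$. Let $\Lambda$ be the closure of their union. Then (i) holds, and every orbit of $\Lambda$ reaches a size of order $1/\eps$.

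The homotopies used in Section~\ref{sec:skel} and in Step 5 are local in time. For fixed $\eps$ they consist of pieces from compact families. They therefore join the beginning of each cell to the base point by a path of bounded length, in such a way that the cell becomes its letter. This proves (ii) for periodic words, with $C$ and $\mathcal K$ independent of the word. For a general sequence, repeat longer and longer central segments periodically and pass to the limit in $\Lambda$. The proof of Theorem~\ref{main} is complete.\hfill$\square$

\section{Complements and open questions}\label{sec:compl}

If the angular momentum is left free, the rotation of the whole system can be prescribed too.

\begin{theorem}\label{inertial}
For $N\ge4$ and all positive masses, every free homotopy class of loops in $\mathcal X$ contains a solution that is periodic in the inertial frame.
\end{theorem}

\begin{proof}
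The shape and $\arg(q_N-q_1)$ give a homotopy equivalence $\mathcal X\to\mathcal S\times S^1$. So a class is determined by a word in $\mathcal G$ and by the total change $\Phi=2\pi m$ of this argument.

Append so many letters $1$ to the word that a chain with small $j$ has $\Phi=2\pi m$ over the whole word. Start the proof of Proposition~\ref{prop:skel} from this chain. Add the angular momentum to the unknowns, and $\Phi=2\pi m$ to the equations. The enlarged system is nondegenerate by Lemma~\ref{lem:arcs}.

No merged block contains both $1$ and $N$, so $\Phi$ is defined on all the skeletons. It converges in $C^1$ in Lemmas~\ref{lem:exc} and \ref{lem:ins}, and uniformly in Section~\ref{sec:glue}. Those arguments therefore apply to the enlarged system, and give a solution with $\Phi=2\pi m$.
\end{proof}

The compactness of $\Lambda$ has two further consequences. The second concerns a question of Montgomery \cite{halfway}, who asked whether all topological types can be realized within one fixed annulus around the virial surface. It answers that question for $N\ge4$ and braids modulo the center.

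\begin{corollary}
Let $N\ge4$, $E<0$ and $J\in\R$.
\begin{itemize}
\item[(i)] The flow on $\Lambda\subset\mathcal M(E,J)$ has positive topological entropy.
\item[(ii)] There is $k<1$ such that every class of loops in $\mathcal S$ contains a periodic orbit of $\mathcal M(E,J)$ along which the potential lies between $2|E|/(1+k)$ and $2|E|/(1-k)$.
\end{itemize}
\end{corollary}

\begin{proof}
The group $\pi_1(\mathcal S)$ contains a free group of rank two, so it has exponential growth. By Theorem~\ref{main}(ii), lifts of orbits that start in $\mathcal K$ reach exponentially many translates of $\mathcal K$ within time $t$. Two orbits that stay close for this time have lifts that end at bounded distance. So there are exponentially many separated orbits, which proves (i).

The potential is bounded on $\Lambda$. The kinetic energy is bounded away from zero, because at every time either the triple or the pair has angular momentum bounded away from zero. This proves (ii).
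\end{proof}

The construction needs at least one body outside the triple, to supply the angular momentum of each visit. It therefore does not answer (Q) for three bodies with $J=0$. Nor does it apply to the Platonic problem of \cite{FGN} with one generating particle, which has too few degrees of freedom. That paper also introduces systems with several generating particles. It would be interesting to know whether a tight binary among them makes every homotopy class accessible there as well.

\end{document}
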